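\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{tikz}

\def\pn{\operatorname{pn}}
\def\ap{\operatorname{ap}}
\def\hal{\hfill$\blacksquare$}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{On alternating paths and pages in convex geometric drawings of $K_{m,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s asked how long a noncrossing alternating path one can always find
among $n$ red and $n$ blue points in convex position. We show that there is
always one with at least $(4-2\sqrt2)n$ vertices. This matches a known
construction up to $o(n)$. The same method determines the asymptotic pagenumber
of the complete bipartite graph, namely $\pn(K_{n,n})=(2-\sqrt2)n+o(n)$, where
the earlier bounds were $n/2$ and $2n/3+1$. For color classes of sizes $m$ and
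$n$, both answers are governed by the quantity $m+n-\sqrt{m^2+n^2}$.
\end{abstract}

\section{Introduction}

The eight points in Figure~\ref{fig:one} lie on a circle, four in each of two
colors. The solid segments are disjoint, each joins points of different colors,
and a single line crosses all of them. The dashed segments link them into a
noncrossing path along which the colors alternate.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.3]
\foreach \i in {1,...,8} {\coordinate (p\i) at ({45*\i-22.5}:1);}
\draw[gray] (0,0) circle (1);
\draw[thick] (p2)--(p3) (p1)--(p4) (p5)--(p8) (p6)--(p7);
\draw[thick,dashed] (p3)--(p1) (p4)--(p5) (p8)--(p6);
\foreach \i in {1,2,5,6} {\filldraw (p\i) circle (0.06);}
\foreach \i in {3,4,7,8} {\filldraw[fill=white] (p\i) circle (0.06);}
\end{tikzpicture}
\caption{A separated matching, extended to an alternating path.}
\label{fig:one}
\end{figure}

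\noindent{\bf Definition }
An $(m,n)$--{\em necklace} is a set of $m\ge1$ red and $n\ge1$ blue points on a
circle. Its {\em edges} are the $mn$ red--blue segments, which form a convex
geometric drawing of $K_{m,n}$. We consider three kinds of sets of edges:
\begin{description}
\item{(i)} a {\em page} is a set of edges no two of which cross;
\item{(ii)} an {\em alternating path} is a page that forms a path; and
\item{(iii)} a {\em separated matching} is a set of pairwise disjoint edges, all
crossed by one line.
\end{description}

Let $\ap(m,n)$ be the largest $k$ such that every $(m,n)$--necklace has an
alternating path with $k$ vertices. The {\em pagenumber} (or book thickness)
$\pn(K_{m,n})$ is the least $t$ such that the edges of some $(m,n)$--necklace
can be partitioned into $t$ pages.

\subsection{The main results}

Throughout the paper we write
$$
N:=m+n,\qquad Y:=m+n-\sqrt{m^2+n^2}.
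$$
Terms $o(N)$ are uniform in the ratio $m/n$. Our first result settles, up to
lower order terms, the problem of Erd\H{o}s of determining $\ap(n,n)$
(see~\cite{bmp,kpt}).

\begin{theorem}\label{thm:paths}
We have $2Y\le\ap(m,n)\le 2Y+o(N)$. In particular,
$$\ap(n,n)=(4-2\sqrt2)\,n+o(n)\ \approx\ 1.1716\,n.$$
\end{theorem}

The bound $\ap(n,n)\ge n$ is easy. Kyn\v{c}l, Pach, and T\'oth~\cite{kpt}
improved it by a sublinear term. The best earlier lower bound we know of is
$(1+\varepsilon)n$ for a small absolute constant $\varepsilon>0$, due to Mulzer
and Valtr~\cite{mv}. The upper bound $4n/3+o(n)$ of~\cite{aght,kpt} was
conjectured to be tight, until Cs\'oka, Bl\'azsik, Bodor, and
Lenger~\cite{cbbl} found necklaces that give $(4-2\sqrt2)n+o(n)$. They also
considered color classes of different sizes. Thus our contribution to
Theorem~\ref{thm:paths} is the lower bound.

The study of $\pn(K_{m,n})$ goes back to Bernhart and Kainen~\cite{bk}.

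\begin{theorem}\label{thm:pages}
We have $Y-10\le\pn(K_{m,n})\le Y+o(N)$. In particular,
$$\pn(K_{n,n})=(2-\sqrt2)\,n+o(n)\ \approx\ 0.5858\,n.$$
\end{theorem}

Muder, Weaver, and West~\cite{mww} proved $\pn(K_{n,n})\le\lceil 3n/4\rceil$,
and Enomoto, Nakamigawa, and Ota~\cite{eno} lowered this to
$\lfloor 2n/3\rfloor+1$. In the other direction, every $(n,n)$--necklace has at
least $n/2$ pairwise crossing edges. To our knowledge these were the best
asymptotic bounds, and Theorem~\ref{thm:pages} improves both.

The two theorems follow from the next pair of statements. Part (a) below,
together with~\cite{cbbl}, also shows that the constant in the necklace folding
problem studied there is $2-\sqrt2$.

\begin{theorem}\label{thm:lower}
In every $(m,n)$--necklace,
{\rm (a)} there is a separated matching with at least $Y$ edges; and
{\rm (b)} every partition of the edges into pages has at least $Y-10$ pages.
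\end{theorem}

\begin{theorem}\label{thm:upper}
For every $\varepsilon>0$ there are $r$ and $N_0$ with the following property.
If $N\ge N_0$, then some $(m,n)$--necklace changes color at most $r$ times
around the circle, has no separated matching with more than $Y+\varepsilon N$
edges, and admits a partition of its edges into at most $Y+\varepsilon N$ pages.
\end{theorem}

Two of our devices resemble ones that \'Abrego, Fern\'andez--Merchant, Lea\~nos, and
Salazar~\cite{afls} used to count $(\le k)$--sets in $3$--decomposable point
sets. The first is a {\em window inequality}: an object confined to a window of
width $w$ can move in one direction at most $w$ more than it moves in the other.
They apply it to a point in the middle of a circular sequence. We apply it to a
walk driven by the colors of the necklace, and we tune $w$ to the necklace. The
second device is to split the points into clusters and to treat {\em
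homogeneous} and {\em heterogeneous} pairs separately, which is how we prove
Theorem~\ref{thm:upper}. No theorem of~\cite{afls} is needed.

Some other ingredients also have precedents. The walk is the usual walk
reflected at two barriers, which also appears as the carrier of the box--ball
system~\cite{tm}. Averaging over a family of separated matchings, at a scale
adapted to the necklace, is the approach of~\cite{mv}. The nested scales in
Theorem~\ref{thm:upper} follow the deletion codes of Bukh, Guruswami, and
H{\aa}stad~\cite{bgh} and the necklaces of~\cite{cbbl}. The main new ingredients
are the potentials (\ref{eq:Phi}) and (\ref{eq:Psi}).

Section~\ref{sec:main} derives Theorems~\ref{thm:paths} and~\ref{thm:pages}.
Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, and
Theorem~\ref{thm:upper} in Section~\ref{sec:upper}, with one calculation
deferred to the Appendix. Section~\ref{sec:remarks} says what remains open.

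\section{Proof of Theorems~\ref{thm:paths} and~\ref{thm:pages}}\label{sec:main}

Theorem~\ref{thm:pages} is immediate from Theorems~\ref{thm:lower}(b)
and~\ref{thm:upper}.

List the edges of a separated matching in the order in which the line meets
them, and join the blue end of each to the red end of the next. Each new edge
lies between two consecutive matching edges, so we get an alternating path.
Hence Theorem~\ref{thm:lower}(a) gives $\ap(m,n)\ge2Y$.

The converse reduction is also known~\cite{kpt}, and we include its short proof.
Let $v_1,\ldots,v_k$ be an alternating path, with $k\ge3$, in the necklace of
Theorem~\ref{thm:upper}. Let $P$ be the convex polygon that its vertices span.
For each $i$, the points $v_1,\ldots,v_i$ form an interval of vertices of $P$
with $v_i$ at one end, since otherwise some edge of the path would have
unvisited vertices on both sides. So every edge of the path is a side of $P$ or
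crosses the line $v_1v_k$. At most $r$ sides of $P$ have ends of different
colors. Taking every other edge of the path and discarding the sides of $P$, we
obtain a separated matching. Thus $\lfloor k/2\rfloor-r\le Y+\varepsilon N$.
\hal

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We will use the elementary facts
\begin{equation}\label{eq:Y}
0<Y<\min\{m,n\},\qquad Y\le\Bigl(1-\tfrac1{\sqrt2}\Bigr)N,\qquad
2mn-Y^2=2Y(N-Y).
\end{equation}

Number the points $1,\ldots,N$ around the circle, and extend the numbering
periodically to all integers. Give the interval $I_u:=[u-1,u]$ the color of
point $u$. This colors the real line, and the circle $\mathbb R/N\mathbb Z$.
The walks and potentials below are continuous and piecewise linear. In
statements about colors and derivatives we ignore sets of measure zero.

\subsection{Two walks in a window}

Fix a real $w>0$. A {\em forward walk} is an $N$--periodic function
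$\zeta:\mathbb R\to[0,w]$, and a {\em backward walk} is an $N$--periodic function
$\eta:\mathbb R\to[0,w]$, such that
$$
\zeta'=\begin{cases}
+1&\text{on blue, if }\zeta<w,\\
-1&\text{on red, if }\zeta>0,\\
0&\text{otherwise,}
\end{cases}
\qquad
\eta'=\begin{cases}
-1&\text{on blue, if }\eta<w,\\
+1&\text{on red, if }\eta>0,\\
0&\text{otherwise.}
\end{cases}
$$
The rule for $\zeta$ defines a continuous map $\zeta(0)\mapsto\zeta(N)$ from
$[0,w]$ to itself, and a fixed point gives a forward walk. A backward walk is a
forward walk of the mirror image of the necklace, read in reverse, so it exists
too.

A walk {\em moves} where its derivative is not zero. By periodicity, in one
period it moves on as much red length as blue length. We call this common length
its {\em activity}.

Let $V$ be a union of $c(V)$ disjoint open arcs of the circle. We also allow $V$
to be empty or the whole circle, with $c(V)=0$. A point is {\em misplaced} for
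$V$ if it is red and outside $V$, or blue and inside $V$. Let $d(V)$ be the total
length of the misplaced points. The set that matters most is
$$U:=\{a:\zeta(a)+\eta(a)<w\}.$$

\begin{proposition}\label{pro:window}
At the left end of each arc of $U$ we have $(\zeta,\eta)=(w,0)$, and at the right
end we have $(\zeta,\eta)=(0,w)$. Both walks have activity
$$f(w):=\min_V\bigl(d(V)+c(V)w\bigr)=d(U)+c(U)w.$$
Moreover, $w$ can be chosen so that $f(w)=Y$, and then $w\le Y$.
\end{proposition}

\noindent{\em Proof.}
On the blue points of $U$ both walks move, so $(\zeta+\eta)'=0$. On red points,
$\zeta+\eta$ decreases only if $\eta=0$, and increases only if $\zeta=0$. The sum
equals $w$ at the ends of an arc of $U$. It decreases just after the left end and
increases just before the right end. This gives the first assertion.

Now we use the window inequality. On each arc of $V$, the distance that $\zeta$
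moves down is at most $w$ plus the distance that it moves up, and the latter is
at most the blue length of the arc. Outside $V$ it moves down by at most the red
length there. Hence the activity of $\zeta$ is at most $d(V)+c(V)w$.

For $V=U$ all these estimates are equalities. Indeed, $\zeta$ falls from $w$ to
$0$ on each arc of $U$, and it moves on all blue points of $U$. It also moves on
all red points outside $U$, since otherwise $\zeta=0$ and $\eta=w$ on a red
interval, against the rule for $\eta$. So $\zeta$ has activity $f(w)$. The
minimum defining $f(w)$ is unchanged by reflection, so $\eta$ has activity $f(w)$
as well.

The function $f$ is concave, and hence continuous, on $(0,\infty)$. Taking for
$V$ the red set shows that $f(w)\le Nw$. If $w>N$, then $\zeta$ cannot reach both
$0$ and $w$, so it moves on all points of one color, and $f(w)=\min\{m,n\}$. By
(\ref{eq:Y}), some $w$ satisfies $f(w)=Y$. For this $w$ we have $c(U)\ge1$, since
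$c(U)=0$ would give $f(w)\in\{m,n\}$. Thus $w\le Y$. \hal

\bigskip

From now on $f(w)=Y$, and we put $g:=N-Y$. We attach two clocks to each walk. Let
$T_R$ have derivative $0$ on the blue points where $\zeta$ moves, and $1$
elsewhere. Let $T_B$ have derivative $0$ on the red points where $\zeta$ moves,
and $1$ elsewhere. Define $S_R$ and $S_B$ in the same way from $\eta$. We can
choose the additive constants so that
$$T_B-T_R=\zeta,\qquad S_R-S_B=\eta.$$
All four clocks are nondecreasing and gain $g$ per period. The clocks $T_R,S_R$
have derivative $1$ on red, and $T_B,S_B$ have derivative $1$ on blue.

We pass from lengths back to points by means of the following observation.

\begin{proposition}\label{pro:cell}
Let $F$ be continuous and piecewise linear on a unit square, with both partial
derivatives at least $\omega\ge0$, where $\omega$ is a measurable function. Let
$F^+$ be the smaller of the averages of $F$ on the right and top sides. Let $F^-$
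be the larger of its averages on the left and bottom sides. Then
$\iint\omega\le F^+-F^-$.
\end{proposition}

\noindent{\em Proof.}
Let $\overline F$ be the average of $F$ on the diagonal from the top left corner
to the bottom right corner. Integrating either partial derivative over the
triangle below this diagonal shows that the integral of $\omega$ there is at most
$\overline F-F^-$. Likewise, its integral over the other triangle is at most
$F^+-\overline F$. \hal

\subsection{Proof of Theorem~\ref{thm:lower}(a)}

Consider the potential
\begin{equation}\label{eq:Phi}
\Phi(a,b):=\max\{T_R(a)+T_B(b),\ T_B(a)+T_R(b)\}.
\end{equation}
It is nondecreasing in each variable, and $\Phi(a+N,b+N)=\Phi(a,b)+2g$.

Let $\Lambda$ be the set of pairs $(a,b)$ of different colors in which $\zeta$ is
smaller at the red member than at the blue member. If $(a,b)\in\Lambda$ and $a$
is red, then the first term in (\ref{eq:Phi}) is the larger. If $a$ is blue, the
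second is. Either way, both partial derivatives of $\Phi$ equal $1$ on $\Lambda$.

Suppose that $a$ is red, $b$ is blue, and $\zeta(a)\ge\zeta(b)$. Since $\zeta<w$
on red and $\zeta>0$ on blue, $\zeta$ moves at both $a$ and $b$. A periodic walk
crosses each level as often upwards as downwards. Hence the values of $\zeta$
have the same distribution on its moving red points as on its moving blue points.
This distribution has mass $Y$ and no atoms. So these pairs $(a,b)$ have area
$Y^2/2$ in the torus $(\mathbb R/N\mathbb Z)^2$. By (\ref{eq:Y}), the area of
$\Lambda$ in the torus is
$$2mn-Y^2=2gY.$$

Let $s$ be the largest size of a separated matching. Consider the pairs $(u,v)$
of integers of different colors with $u<v<u+N$. The {\em rank} of such a pair is
the largest $k$ for which there are integers
$$u=u_1<\cdots<u_k<v_k<\cdots<v_1=v$$
with $u_i$ and $v_i$ of different colors for each $i$. The edges $u_iv_i$ form a
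separated matching, so all ranks lie in $\{1,\ldots,s\}$.

If $u<u'$ and $v'<v$, then $(u,v)$ has larger rank than $(u',v')$. So the pairs
of a given rank form a chain in the coordinatewise order, invariant under the
shift by $(N,N)$. If $(u,v)$ precedes $(u',v')$ in this chain, then by
monotonicity the value $\Phi^+$ for $I_u\times I_v$ is at most the value $\Phi^-$
for $I_{u'}\times I_{v'}$. Apply Proposition~\ref{pro:cell} with $\omega$ the
indicator function of $\Lambda$, and sum over one period of the chain. We find
that the squares of one rank contain area at most $2g$ of $\Lambda$. The squares
of all ranks cover $\Lambda$, so $2gs\ge2gY$. \hal

\subsection{Proof of Theorem~\ref{thm:lower}(b)}

We now need a potential that increases when an arc grows at either end. Put
\begin{equation}\label{eq:Psi}
\Psi(a,b):=\max\{T_B(b)-S_R(a),\ T_R(b)-S_B(a)\}.
\end{equation}
It is nonincreasing in $a$, nondecreasing in $b$, and $1$--Lipschitz in each
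variable. Also, $\Psi(a,b+N)=\Psi(a-N,b)=\Psi(a,b)+g$. We will use $\Psi$ to give
the edges weights, so that the total weight is large and each page is light.

\subsubsection{The potential $\Psi$ is almost additive}

Let $E_R:=T_R-S_R$ and $E_B:=T_B-S_B-w$, so that $E_B-E_R=\zeta+\eta-w$. On red
points $E_R'=0$. If moreover $E_B>E_R$, then both walks are positive, so both
move and $E_B'=0$. On blue points $E_B'=0$. If moreover $E_R>E_B$, then both
walks are below $w$, so both move and $E_R'=0$. Thus $\max\{E_R,E_B\}$ is
constant. Adding a common constant to $S_R$ and $S_B$, we assume that
\begin{equation}\label{eq:norm}
\max\{T_R-S_R,\ T_B-S_B-w\}=0\quad\text{everywhere.}
\end{equation}

\begin{proposition}\label{pro:additive}
For all real $a,x,b$ we have $0\le\Psi(a,x)+\Psi(x,b)-\Psi(a,b)\le w$. In
particular, $0\le\Psi(a,a)\le w$.
\end{proposition}

\noindent{\em Proof.}
The pair $(T_B-S_R,\,T_R-S_B)$ equals $(\zeta,\eta)$ where $E_R=0$, and equals
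$(w-\eta,w-\zeta)$ where $E_B=0$. So both of its entries always lie in $[0,w]$.

The sum $\Psi(a,x)+\Psi(x,b)$ is a maximum of four terms. Two of them are the
terms of $\Psi(a,b)$, increased by $T_B(x)-S_R(x)$ and by $T_R(x)-S_B(x)$,
respectively. This gives the lower bound, and the upper bound for these two
terms. By (\ref{eq:norm}), the other two are at most $T_R(b)-S_R(a)+w$ and
$T_B(b)-S_B(a)$. Neither exceeds $T_B(b)-S_R(a)+w$. \hal

\subsubsection{Bounding the total weight}

Let
$$
\Omega:=\{(a,b): a\text{ red},\ b\text{ blue},\ \eta(a)<\zeta(b)\}\ \cup\
\{(a,b): a\text{ blue},\ b\text{ red},\ \eta(a)>\zeta(b)\}.
$$
The first term in (\ref{eq:Psi}) minus the second is $\zeta(b)-\eta(a)$. Hence
$\partial_a\Psi=-1$ and $\partial_b\Psi=1$ on $\Omega$.

A page may contain many short edges side by side, so we discard a band around the
diagonal. Let $\Omega^*$ be the part of $\Omega$ on which $\Psi$ is not congruent
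modulo $g$ to a number in $[-4,w+4]$. For $1\le u<v\le N$, the {\em weight} of an
edge $uv$ is the area of $\Omega^*$ in $(I_u\times I_v)\cup(I_v\times I_u)$. Put
$G:=g-w$. By (\ref{eq:Y}) and Proposition~\ref{pro:window},
\begin{equation}\label{eq:G}
G\ge N-2Y\ge(\sqrt2-1)N>w.
\end{equation}

\begin{proposition}\label{pro:total}
The total weight of the edges is at least $2GY-8N$.
\end{proposition}

\noindent{\em Proof.}
First we find the area of $\Omega$ in the torus. Both walks are below $w$ on red
and positive on blue. So if $a$ and $b$ have different colors and
$(a,b)\notin\Omega$, then $\eta$ moves at $a$ and $\zeta$ moves at $b$. The values
of each walk have the same distribution on its moving red points as on its moving
blue points. These two distributions, one for each walk, have mass $Y$ and no
atoms. In their product, the omitted pairs with $a$ red correspond to
$\eta\ge\zeta$, and those with $a$ blue to $\eta\le\zeta$. Together they have
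area $Y^2$, so $\Omega$ has area $2mn-Y^2=2gY$.

The discarded part is covered by the set of $(a,b)\in\Omega$ with
$-4\le\Psi(a,b)\le w+4$, taken in the plane modulo the shift by $(N,N)$. If one
variable is fixed, then $\Psi$ is monotone in the other, with slope $\pm1$ on
$\Omega$. This has the following consequence.
\begin{description}
\item{$(*)$} Let $X$ be a periodic set of length $|X|$ per period. The pairs in
$\Omega$ with $a\in X$, and with $\Psi(a,b)$ in a given interval of length
$\lambda$, have area at most $\lambda|X|$. The same holds with $b\in X$.
\end{description}
So the ranges $[-4,0]$ and $[w,w+4]$ account for area at most $8N$.

It remains to consider the pairs in $\Omega$ with $0<\Psi(a,b)<w$. By $(*)$, those
with a member misplaced for $U$ have area at most $2d(U)w$. In each of the others
the red member is in $U$ and the blue member is not, so an end of an arc of $U$
lies between $a$ and $b$. Let $x$ be the one nearest to $a$. Both $E_R$ and $E_B$
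vanish at $x$, and so Proposition~\ref{pro:window} gives
$$
\Psi(a,x)=\begin{cases}
\max\{w+S_R(x)-S_R(a),\ S_B(x)-S_B(a)\}&\text{if $x$ is a left end,}\\
\max\{S_R(x)-S_R(a),\ w+S_B(x)-S_B(a)\}&\text{if $x$ is a right end.}
\end{cases}
$$
The same formula gives $\Psi(x,x)=w$, so $a<x<b$ would force $\Psi(a,b)\ge w$.
Hence $b<x<a$, and $\Psi(a,x)\ge\Psi(a,b)>0$.

If $x$ is a left end, then $a$ is red and $S_R(a)-S_R(x)<w$, so $[x,a]$ has red
length less than $w$. If $x$ is a right end, then $a$ is blue, and in the same way
$[x,a]$ has blue length less than $w$. So each of the $2c(U)$ ends confines $a$ to
a set of length at most $w$. By $(*)$, these pairs have area at most $2c(U)w^2$.

Since $d(U)+c(U)w=Y$, the discarded area is at most $2Yw+8N$. What remains is at
least $2gY-2Yw-8N=2GY-8N$. \hal

\subsubsection{Bounding the weight of a page}

Let $\chi(x):=\min\{\max\{x-4,0\},G\}$. For $0\le a\le b\le N$, define
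$$
p(a,b):=\Psi(a,b)-w,\qquad q(a,b):=-\Psi(b,a),\qquad \Theta:=\chi(p)+\chi(q).
$$
None of these functions decreases when $[a,b]$ grows, and $0\le\Theta\le2G$.
Proposition~\ref{pro:additive} and monotonicity give
\begin{equation}\label{eq:pq}
-w\le p\le g,\qquad -w\le q\le g,\qquad |p-q|\le w.
\end{equation}
It follows that $4<p(a,b)<G-4$ if $(a,b)\in\Omega^*$, and that $4<q(a,b)<G-4$ if
$(b,a)\in\Omega^*$. So both $-\partial_a\Theta$ and $\partial_b\Theta$ are at least
the number of the pairs $(a,b)$, $(b,a)$ that lie in $\Omega^*$.

For $1\le u<v\le N$, consider the square $I_u\times I_v$. Let $\Theta^+(u,v)$ be
the smaller of the averages of $\Theta$ on the sides $a=u-1$ and $b=v$. Let
$\Theta^-(u,v)$ be the larger of its averages on the sides $a=u$ and $b=v-1$.
Proposition~\ref{pro:cell}, with the first variable reversed, shows that an edge
$uv$ has weight at most $\Theta^+(u,v)-\Theta^-(u,v)$. Together with monotonicity,
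it also gives
\begin{equation}\label{eq:sandwich}
\Theta(u,v-1)\le\Theta^-(u,v)\le\Theta^+(u,v)\le\Theta(u-1,v).
\end{equation}

The next claim handles the places where a page branches.

\begin{claim}\label{cla:branch}
Let $1\le u<s<v\le N$ be integers. If $\Theta(u-1,s)$ and $\Theta(s-1,v)$ are both
positive, then their sum is at most $\Theta(u,v-1)$.
\end{claim}

\noindent{\em Proof.}
For $0\le a\le x\le b\le N$, Proposition~\ref{pro:additive} gives
$p(a,x)+p(x,b)\le p(a,b)$ and $q(a,x)+q(x,b)\le q(a,b)$. It also shows that each of
the mixed sums
\begin{align*}
p(a,x)+q(x,b)&=\Psi(a,x)-\Psi(b,x)-w,\\
q(a,x)+p(x,b)&=\Psi(x,b)-\Psi(x,a)-w
\end{align*}
is at most $\min\{p(a,b),q(a,b)\}$. Since $b\le a+N$, each is also at most $G$.

Write $p_1,q_1$ for the values at $(u-1,s)$, write $p_2,q_2$ for those at
$(s-1,v)$, and write $p,q$ for those at $(u,v-1)$. Taking $(a,x,b)=(u,s,v-1)$ and
using the Lipschitz property, we get
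$$
p_1+p_2\le p+3,\qquad q_1+q_2\le q+3,\qquad
\max\{p_1+q_2,\ q_1+p_2\}\le\min\{p,q,G\}+3.
$$
Also $p_i\le p+1$ and $q_i\le q+1$. Call a number {\em large} if it exceeds $4$. By
hypothesis, for each $i$ at least one of $p_i,q_i$ is large.

Consider the pairs $(p_1,q_2)$ and $(q_1,p_2)$. If both members of a pair are
large, then their $\chi$--values sum to at most
$$\min\{p,q,G\}-5\le\min\{\chi(p),\chi(q)\}-1.$$
Otherwise they sum to at most $\max\{\chi(p),\chi(q)\}+1$. So we are done if at
least one of the two pairs has both members large.

In the remaining case, either only $p_1,p_2$ are large or only $q_1,q_2$ are. The
two possibilities are symmetric, so assume the first. The sum in question is then
at most $p-5$. If $p-4\le G$, this is at most $\chi(p)$. Otherwise $\chi(p)=G$, and
(\ref{eq:G}) and (\ref{eq:pq}) give $p-5-G\le\min\{q-4,G\}\le\chi(q)$. \hal

\begin{proposition}\label{pro:page}
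Every page has weight at most $2G$.
\end{proposition}

\noindent{\em Proof.}
Fix a page. For $1\le u<v\le N$, let $W(u,v)$ be the weight of its edges with both
ends in $\{u,\ldots,v\}$. We prove that $W(u,v)\le\Theta^+(u,v)$ by induction on
$v-u$. The case $(u,v)=(1,N)$ then gives the result.

It suffices to show that the edges counted in $W(u,v)$, other than $uv$, have
weight at most $\Theta^-(u,v)$. For $v=u+1$ there are none. Otherwise, let $s$ be
the largest neighbor of $u$ in the page with $u<s<v$, or let $s=u+1$ if there is no
such neighbor. As the page has no crossings, the weight in question is
$W(u,s)+W(s,v)$.

By monotonicity, $\Theta^+(u,s)$ and $\Theta^+(s,v)$ are each at most
$\Theta^-(u,v)$. This settles the case in which one of the two summands is zero.
If both are positive, then the induction hypothesis, (\ref{eq:sandwich}), and
Claim~\ref{cla:branch} give
$$W(u,s)+W(s,v)\le\Theta(u-1,s)+\Theta(s-1,v)\le\Theta(u,v-1)\le\Theta^-(u,v),$$
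as required. \hal

\subsubsection{Conclusion of the proof}

If the edges are partitioned into $t$ pages, then Propositions~\ref{pro:total}
and~\ref{pro:page} give $2Gt\ge2GY-8N$. By (\ref{eq:G}), we conclude that
$t\ge Y-4(\sqrt2+1)>Y-10$. \hal

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

\subsection{The necklace}

Put $\rho:=m/N$, $\beta:=n/N$, and $\gamma:=Y/N$. Then
$(1-\gamma)^2=\rho^2+\beta^2$ and $\rho\beta\le\gamma<\min\{\rho,\beta\}$. Define
$$
\alpha_1:=\frac{\beta-\gamma}{2\beta-\gamma},\qquad
\alpha_2:=\frac{\rho-\gamma}{2\rho-\gamma},
$$
so that
\begin{equation}\label{eq:alpha}
\beta(1-2\alpha_1)=\gamma(1-\alpha_1),\qquad \rho(1-2\alpha_2)=\gamma(1-\alpha_2).
\end{equation}
From $\gamma\beta\ge\rho\beta^2\ge\rho(1-2\rho)$ we get $\alpha_2\le\rho$. In the
same way $\alpha_1\le\beta$. So there are $\theta_1,\theta_2\ge0$, with sum $1$, such
that $\theta_1(1-\alpha_1)+\theta_2\alpha_2=\rho$. We can rewrite (\ref{eq:alpha}) as
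$$
\rho(1-\alpha_1)+\beta\alpha_1=(1-\gamma)(1-\alpha_1),\qquad
\rho\alpha_2+\beta(1-\alpha_2)=(1-\gamma)(1-\alpha_2).
$$
With weights $\theta_1,\theta_2$, the left sides average to
$\rho^2+\beta^2=(1-\gamma)^2$. Therefore
\begin{equation}\label{eq:average}
\theta_1\alpha_1+\theta_2\alpha_2=\gamma.
\end{equation}

Fix an integer $M\ge\max\{8,10/\varepsilon\}$. Divide $\mathbb R/N\mathbb Z$ into
$M$ half-open arcs of length $\ell:=N/M$, called {\em clusters}. For
$j=1,\ldots,M$, put
$$D_j:=\ell M^{j-M-1},\qquad d_j:=\ell M^{-j-M},$$
and color the $j$--th cluster as follows.
\begin{description}
\item{(i)} Divide the cluster into {\em periods} of length $D_j$.
\item{(ii)} Divide each period into a {\em block} of type $1$ and length
$\theta_1D_j$, followed by a block of type $2$ and length $\theta_2D_j$.
\item{(iii)} Divide each block into $D_j/d_j$ equal cells, and each cell into a red
{\em run} followed by a blue run. In type $1$ the blue run is a fraction $\alpha_1$
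of the cell. In type $2$ the red run is a fraction $\alpha_2$ of the cell.
\end{description}
Each period has red density $\rho$. The total number of runs is at most
$C:=4M^{2M+1}$.

Our necklace consists of the $N$ integer points, each with the color of its run.
Its number of red points differs from $m$ by at most $C$, which we correct at the
end. An edge is {\em homogeneous} if its ends lie in the same cluster, and {\em
heterogeneous} otherwise.

A {\em ladder} is a sequence of pairs of integers $(u_1,v_1),\ldots,(u_k,v_k)$,
each representing a heterogeneous edge modulo $N$, in which the $u_i$ are strictly
increasing and the $v_i$ are strictly monotone. Its {\em span} is
$|u_k-u_1|+|v_k-v_1|$. The following estimate is proved in the Appendix.

\begin{claim}\label{cla:ladder}
If $N$ is large enough in terms of $M$, then a ladder of span $L$ has at most
$(\gamma+7/M)L+N/M$ terms.
\end{claim}

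\subsection{Bounding the separated matchings}

The line that crosses a separated matching meets the circle in two points. Each
homogeneous edge of the matching lies in a cluster containing one of them, so
there are at most $N/M+1$ such edges. The heterogeneous edges form a ladder of span
at most $N$. By Claim~\ref{cla:ladder}, the matching has at most $Y+9N/M+1$ edges.

\subsection{Bounding the number of pages}

Put a homogeneous edge in page $i$ if its first end is the $i$--th point of its
cluster. This uses at most $N/M+1$ pages.

For the heterogeneous edges we use $t:=\lceil Y+7N/M\rceil$ further pages. We
assign them by a longest path argument, of the kind familiar from circular
colorings. Let $\mathcal E$ be the set of pairs of integers $(u,v)$, with
$u<v<u+N$, that represent heterogeneous edges. Write $(u,v)\prec(u',v')$ if $u<u'$
and $v<v'$. The map $\sigma(u,v):=(v,u+N)$ is an automorphism of
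$(\mathcal E,\prec)$, and its orbits correspond to the heterogeneous edges. For
$e\in\mathcal E$, define
$$
h(e):=\sup\Bigl\{k+\frac tN(u_1+v_1)\ :\
(u_1,v_1)\prec\cdots\prec(u_k,v_k)=e\ \text{ in }\mathcal E\Bigr\}.
$$
Claim~\ref{cla:ladder} shows that $h(e)$ is finite. We have $h(\sigma e)=h(e)+t$,
and $h(e')\ge h(e)+1$ whenever $e\prec e'$.

Assign the edge represented by $e$ to the class $\lfloor h(e)\rfloor$ modulo $t$.
This does not depend on the representative. Two crossing edges have
representatives with $e\prec e'\prec\sigma e$, and then
$1\le\lfloor h(e')\rfloor-\lfloor h(e)\rfloor\le t-1$. So each class is a page, and
in total we have used at most $Y+8N/M+2$ pages.

\subsection{Conclusion of the proof}

Recolor at most $C$ points to obtain an $(m,n)$--necklace. It changes color at most
$r:=3C$ times. The largest separated matching grows by at most $C$ edges, and the
edges at the recolored points fit into $C$ new pages, each a star. For large $N$,
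both bounds are thus at most $Y+10N/M\le Y+\varepsilon N$. \hal

\section{Concluding remarks}\label{sec:remarks}

Theorems~\ref{thm:paths} and~\ref{thm:pages} determine the leading terms whenever
$m$ and $n$ are of the same order. They do not give exact values. The lower bounds
hold for all $m$ and $n$, but the construction needs many scales and approaches
them slowly. It would be interesting to find the order of magnitude of
$\ap(n,n)-(4-2\sqrt2)n$ and of $\pn(K_{n,n})-(2-\sqrt2)n$.

\bigskip
\bigskip

\noindent{\bf \Large Appendix: Proof of Claim~\ref{cla:ladder}}

\bigskip

Join consecutive terms of the ladder by segments. This gives a curve in the
$(u,v)$--plane that is strictly monotone in both coordinates. Cut it into {\em
pieces} wherever $u$ or $v$ passes an end of a run. There are at most
$C(L/N+2)+1$ pieces.

For a subcurve, let $\Delta u$ and $\Delta v$ be the lengths of its two
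projections. The {\em value} of a piece is $\min\{\Delta u,\Delta v\}$ if its two
runs have different colors and lie in different clusters, and is $0$ otherwise.
The number of terms of the ladder in the interior of a piece exceeds its value by
at most $1$. So the number of terms is at most the total value plus $2C(L/N+2)+3$.
For large $N$, it therefore suffices to show that the total value is at most
$(\gamma+6/M)L+6N/M^2$.

Consider a maximal subcurve on which $u$ stays in cluster $i$ and $v$ stays in
cluster $j\ne i$. Exchanging the coordinates if necessary, assume that $i<j$. Then
$d_j\le d_i/M$ and $D_i\le D_j/M$. We bound the value on larger and larger
subcurves.

\bigskip
\noindent{\em One run against one block}
\medskip

Suppose that $u$ stays in one run and $v$ stays in one block of type $1$. The
projection on the $v$--axis has blue length at most $\alpha_1\Delta v+d_j$, and red
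length at most $(1-\alpha_1)\Delta v+d_j$. So if the run is red, the value is at
most $\alpha_1\Delta v+d_j$. If the run is blue, the value is at most
$$
\min\{\Delta u,\ (1-\alpha_1)\Delta v+d_j\}\le
\frac\gamma\beta\,\Delta u+\alpha_1\Delta v+d_j.
$$
Here we bounded the minimum by the average with weights $\gamma/\beta$ and
$1-\gamma/\beta$, and used the identity $(1-\gamma/\beta)(1-\alpha_1)=\alpha_1$,
which follows from (\ref{eq:alpha}).

\bigskip
\noindent{\em One cluster against one block}
\medskip

Now let $u$ range within cluster $i$, while $v$ stays in the same block. The
projection on the $u$--axis has blue length at most $\beta\Delta u+D_i$, and it
meets at most $4(\Delta u+2D_i)/d_i$ runs. Summing over these runs, we see that the
value is at most
$$
\gamma\Delta u+D_i+\alpha_1\Delta v+\frac{4(\Delta u+2D_i)}M
\le\Bigl(\gamma+\frac4M\Bigr)\Delta u+\alpha_1\Delta v+2D_i.
$$
Exchanging the colors gives the same bound for a block of type $2$, with $\alpha_2$
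in place of $\alpha_1$.

\bigskip
\noindent{\em One cluster against another}
\medskip

Next let $v$ range within cluster $j$. It meets at most $2\Delta v/D_j+4$ blocks. By
(\ref{eq:average}), the terms involving $\alpha_1$ and $\alpha_2$ sum to at most
$\gamma\Delta v+D_j$. The terms $2D_i$ sum to at most $4\Delta v/M+D_j$. Since
$D_j\le\ell/M$, the value is at most
$$\Bigl(\gamma+\frac4M\Bigr)(\Delta u+\Delta v)+\frac{2\ell}M.$$

\bigskip
\noindent{\em The whole curve}
\medskip

The ends of the clusters cut the curve into at most $L/\ell+3$ subcurves. Those
with both coordinates in the same cluster have value $0$. Adding the last bound
over the others gives a total value of at most $(\gamma+6/M)L+6\ell/M$. As
$\ell=N/M$, this is the required estimate. \hal

\end{document}
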